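\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Bord}{\operatorname{Bord}}
\newcommand{\Bordw}{\operatorname{Bord}_3^{\mathrm{w}}}
\newcommand{\Vect}{\operatorname{Vect}_{\C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
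\newtheorem{theorem}[definition]{Theorem}
\newtheorem{theoremdefinition}[definition]{Theorem and Definition}
\newtheorem{construction}[definition]{Construction}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Kummer orbifolds and \\ non-semisimple 3-dimensional TQFTs \\ in complex vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Atiyah's axioms do not force a 3-dimensional topological quantum field theory (TQFT) over~$\C$ to be semisimple. We construct a continuous family of symmetric monoidal functors from the full oriented bordism category to ordinary, ungraded complex vector spaces whose algebra of local operators is $\C[x]/(x^2)$. They are not direct sums of Reshetikhin-Turaev theories, and they do not extend to the circle.

The main construction is a $\Z_2$-orbifold of free fermions, modelled on the Kummer quotient of a complex torus. It also applies to nilpotent deformations of free fermions. We deduce that, up to the signature anomaly, every finite type invariant of integral homology spheres is computed by a TQFT with values in finite-dimensional ungraded complex vector spaces. This includes the Casson invariant.
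\end{abstract}

\tableofcontents

\section{Introduction}

A 3-dimensional topological quantum field theory (TQFT) is a symmetric monoidal functor $\zz\colon \Bord_3 \to \Vect$ from oriented bordisms to complex vector spaces \cite{At}. Finding all such functors is one of the basic problems of quantum topology \cite[Sect.\,8.1]{Oh}. To the best of our knowledge, every example in the literature is a direct sum of Reshetikhin-Turaev theories of semisimple modular categories \cite{Tu}. There are structural reasons why it is hard to leave this class. Theories which extend to the circle belong to it \cite{BDSV}. The generalised orbifolds of Carqueville, Runkel and Schaumann \cite{CRS}, which unify state sums and the gauging of finite symmetries, take Reshetikhin-Turaev theories to Reshetikhin-Turaev theories \cite{CMRSS}.

The axioms themselves leave more room. By \cite{Sa}, every TQFT is a direct sum of \textsl{simple} theories, whose sphere algebra is~$\C$, and \textsl{nilpotent} ones, whose sphere algebra is local with nonzero radical. Nilpotent theories abound in dimension two. It has been open whether they exist in dimension three, cf.~the introduction of \cite{RSP}.

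Non-semisimple invariants of 3-manifolds are plentiful, but the field theories built from them all modify the axioms. Those of Hennings and Lyubashenko type obey a degenerate gluing law for disconnected surfaces \cite{Ke1}, or they are defined only on admissible or non-compact bordisms \cite{DGGPR, Ne, RuW}. The theories of Frohman-Nicas \cite{FN} and Rozansky-Witten \cite{RW} have super vector spaces as state spaces. The functorial versions of the Le-Murakami-Ohtsuki (LMO) invariant impose homological conditions on bordisms \cite{MO, CL, CHM}. A common difficulty is that these invariants vanish once the first Betti number is large. By contrast, a nonzero TQFT with values in $\Vect$ satisfies
\begin{equation}\label{eq:positivity}
\zz(\Sigma_g \times S^1) = \dim \zz(\Sigma_g) > 0 \qquad \text{for every genus } g \, ,
\end{equation}
because the identity of $S^2$ factors through $\Sigma_g$. In ungraded vector spaces of characteristic zero nothing can cancel this trace.

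\medskip

Our first result is that nilpotent theories exist nonetheless. For $\rho \in H^1(M;\Z_2)$ let $\Z_\rho$ be the local system with stalk~$\Z$ and monodromy $(-1)^\rho$. We write $|A|$ for the order of an abelian group~$A$, with the convention that $|A|=0$ if~$A$ is infinite.

\medskip

\noindent
\textbf{Theorem A. }
For every $s \in \C$ there is a TQFT $\K_s \colon \Bord_3 \to \Vect$ with $\K_s(S^2) \cong \C[x]/(x^2)$, whose value on a closed connected 3-manifold~$M$ is
\begin{equation}\label{eq:Ks}
\K_s(M) = s \, |H_1(M;\Z)|^2 + 2 \sum_{0 \neq \rho \in H^1(M;\Z_2)} |H_1(M;\Z_\rho)|^2 \, .
\end{equation}
Its state space in genus~$g$ has dimension $2 \cdot 64^g$ for $g \neq 1$, and $224$ for $g=1$. Dehn twists along non-separating curves act with infinite order. The theories $\K_s$ are indecomposable and pairwise non-isomorphic. None of them is a direct sum of Reshetikhin-Turaev theories, and none extends to the circle in the sense of \cite{BDSV}.

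\medskip

In particular, the rigidity of modular categories \cite{ENO} has no counterpart for general 3-dimensional TQFTs over~$\C$. There are uncountably many of them, and their invariants can be transcendental.

Our second result says that the new class of theories contains the perturbative invariants of homology spheres. As for Reshetikhin-Turaev theory, there is in general a signature anomaly. We treat it by giving each connected bordism an integer weight, which leads to the category $\Bordw$ of Section~\ref{subsec:amplitudes}. Recall that the finite type invariants of integral homology spheres are the functions $\varphi \circ \Omega$, where~$\Omega$ is the LMO invariant and~$\varphi$ is a linear form on trivalent diagrams of bounded degree \cite{LMO, Le}.

\medskip

\noindent
\textbf{Theorem B. }
Let $f = \varphi \circ \Omega$ be a finite type invariant of integral homology 3-spheres, for example the Casson invariant. There is a TQFT $\zz \colon \Bordw \to \Vect$ such that
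\begin{equation}
\zz(M) = f(M)
\end{equation}
for every integral homology sphere~$M$ of weight zero. If~$\varphi$ vanishes on all multiples of the theta graph, then~$\zz$ can be taken to be a functor on $\Bord_3$.

\medskip

The idea behind both theorems comes from Rozansky-Witten theory. If the target is a complex symplectic torus~$X$ of dimension $2n$, the state space of a surface~$\Sigma$ is the exterior algebra $H^*(X,\mathcal O) \otimes \bigwedge(H_1(\Sigma) \otimes \C^n)$. On this space the involution $-1$ of~$X$ acts as fermion parity. Passing to the Kummer orbifold $[X/\pm 1]$ should therefore remove all odd states. It also adds twisted sectors at the fixed points, and these should supply the positive traces in~\eqref{eq:positivity}. We use this picture only as a guide. The orbifold is written down directly, and the axioms are checked by linear algebra.

In Section~\ref{sec:fermions} we construct the amplitudes of $\Z_2$-twisted free fermions and determine exactly how they fail to glue. Section~\ref{sec:orbifolds} contains the main construction, Theorem~\ref{thm:orbifold}. It turns a ``Kummer datum'' into a TQFT, and the smallest datum gives Theorem~A. In Section~\ref{sec:finitetype} we prove a criterion, in terms of characters only, for a 3-manifold invariant to produce a Kummer datum (Theorem~\ref{thm:bosonisation}). We verify it for the LMO invariant and obtain Theorem~B.

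Several ingredients are known. The amplitudes of Section~\ref{sec:fermions} are a variant of those in \cite{FN} and of the torsion functors in \cite{FM, BCGP}. The weighted sum over double covers is the usual finite group orbifold, see \cite{CRS, SW}, and orbifolds of free fermions with non-compact target appear in \cite{Mi}. Section~\ref{sec:finitetype} uses the universal construction of \cite{BHMV}, Kontsevich's description of graphs as symplectic invariants \cite{Ko}, and the interpretation of the LMO invariant as a fermionic integral \cite{BGRT, HT}. What is new is the way in which the untwisted and twisted sectors are combined, so that the gluing axiom holds for all bordisms and without signs.

\section{Bordisms and free fermions}
\label{sec:fermions}

In Section~\ref{subsec:amplitudes} we fix conventions and put the axioms into the form in which we will check them. Section~\ref{subsec:twisted} introduces the twisted fermion amplitudes and proves their gluing law. In Section~\ref{subsec:untwisted} we deduce a trace formula for the untwisted sector.

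\subsection{TQFTs as systems of amplitudes}
\label{subsec:amplitudes}

All manifolds are smooth, compact and oriented. The symbols $\Sigma, \Sigma_i$ denote closed \textsl{connected} surfaces, and $\Sigma^\rev$ is~$\Sigma$ with the opposite orientation.

The category $\Bordw$ of \textsl{weighted bordisms} is the following version of the extended bordism category of \cite{Wa, Tu}. Each component of an object comes with a handlebody which it bounds, and each component of a bordism comes with an integer, its weight. Write $\widehat M$ for a bordism~$M$ capped off by the handlebodies. To compose, choose for each component of $\widehat M$ a 4-manifold which it bounds and whose signature is the weight. Glue these 4-manifolds along the handlebodies, and take the signatures of the resulting components. By Novikov additivity the result does not depend on the choices. The cylinders of weight zero are the identities.

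From now on $\Bord$ stands for either $\Bord_3$ or $\Bordw$, and a TQFT is a symmetric monoidal functor $\Bord \to \Vect$. Our arguments are the same in both cases.

By a \textsl{gluing} $M \rightsquigarrow M'$ along~$\Sigma$ we mean the following. The bordism~$M$ has target~$\emptyset$, its source has two distinguished components $\Sigma_+ = \Sigma$ and $\Sigma_- = \Sigma^\rev$, and the bordism~$M'$ obtained by identifying them is connected. The gluing is \textsl{separating} if~$M$ has two components, and \textsl{non-separating} if~$M$ is connected.

\begin{lemma}\label{lem:amplitudes}
Suppose we are given finite-dimensional vector spaces $E(\Sigma)$, and for every connected bordism $M \colon \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \emptyset$, $k \geqslant 0$, a linear form $E(M)$ on $\bigotimes_i E(\Sigma_i)$, compatibly with reordering the $\Sigma_i$. Extend~$E$ to disjoint unions by tensor products. Assume that
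\begin{enumerate}
\item the cylinder $\Sigma \sqcup \Sigma^\rev \to \emptyset$ gives a non-degenerate pairing, with copairing $\Gamma \in E(\Sigma) \otimes E(\Sigma^\rev)$;
\item for every gluing along~$\Sigma$, $E(M')$ is the contraction of $E(M)$ with~$\Gamma$.
\end{enumerate}
Then~$E$ extends to a TQFT.
\end{lemma}

\begin{proof}
Regard a bordism $X \to Y$ as a bordism $X \sqcup Y^\rev \to \emptyset$, and use (i) to turn its form into a linear map $E(X) \to E(Y)$. This respects disjoint unions and permutations, and it takes cylinders to identities. Any composition can be carried out one boundary component at a time, so (ii) gives functoriality.
\end{proof}

\subsection{Twisted fermions}
\label{subsec:twisted}

Fix an \textsl{even} integer $n \geqslant 2$. For a finitely generated abelian group~$A$, let $t(A)$ be the order of its torsion subgroup, and set
\begin{equation}
F(A) = {\textstyle\bigwedge} (A \otimes_\Z \C^n) = F^\ev(A) \oplus F^\odd(A) \, .
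\end{equation}
A basis $(a_i)$ of~$A$ modulo torsion and the standard basis $(e_j)$ of $\C^n$ give an element $\vol_A = \bigwedge_i \bigwedge_j (a_i \otimes e_j)$ of top degree. As~$n$ is even, $\vol_A$ has even degree and does not depend on $(a_i)$. Let $\int_A \colon F(A) \to \C$ be the coefficient of $\vol_A$.

Let $0 \to C \to A_1 \xrightarrow{j} A_2 \xrightarrow{q} A_3 \to K \to 0$ be exact, with~$C$ and~$K$ finite. Then
\begin{equation}\label{eq:fubini}
t(A_2)^n \int_{A_2} j_*(\vol_{A_1}) \wedge x = \Big( \frac{t(A_1)\, t(A_3)}{|C|\,|K|} \Big)^{\! n} \int_{A_3} q_* x
\qquad \text{for } x \in F(A_2) \, .
\end{equation}
This expresses the familiar fact that $t(A)^{-1}\bigwedge_i a_i$ is, up to sign, multiplicative in exact sequences.

Now let~$X$ be a manifold with a local system $\Z_\rho$. In this subsection all homology and cohomology has coefficients in $\Z_\rho$ or its restrictions. We call a connected manifold \textsl{twisted} if $\rho \neq 0$ on it, in which case $H_0 = \Z_2$. Since $\Z_\rho$ is self-dual, Poincar\'e duality and the universal coefficient theorem take their usual form. Thus a twisted surface of genus~$g$ has $H_2 = 0$ and $H_1 \cong \Z^{2g-2} \oplus \Z_2$.

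For a connected 3-manifold~$M$ put
\begin{equation}
c(M) = \begin{cases}
1 & \text{if $M$ is untwisted,} \\
1/2 & \text{if $M$ has a twisted boundary component,} \\
1/4 & \text{if $M$ is twisted but no boundary component is,}
\end{cases}
\end{equation}
and extend~$c$ multiplicatively to disjoint unions.

\begin{definition}
Let $i \colon \partial M \to M$ be the inclusion. The \textsl{fermion amplitude} of $(M,\rho)$ is the linear form on $F(H_1(\partial M))$ given by
\begin{equation}
F(M,\rho)(x) = \big( c(M)\, t(H_1(M)) \big)^n \int_{H_1(M)} i_* x \, .
\end{equation}
\end{definition}

This form is even, it is multiplicative under disjoint union, and it ignores weights. It vanishes unless $H_1(\partial M) \to H_1(M)$ has finite cokernel. For a cylinder, twisted or not, it is the non-degenerate pairing $y \otimes z \mapsto \int y \wedge z$.

Consider a gluing $M \rightsquigarrow M'$ along~$\Sigma$ and a local system $\Z_\rho$ on~$M'$, which we pull back to~$M$ and~$\Sigma$. Let
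\begin{equation}
\gamma \in F\big(H_1(\Sigma_+) \oplus H_1(\Sigma_-)\big)
\end{equation}
be the image of $\vol_{H_1(\Sigma)}$ under $u \mapsto (u,-u)$.

\begin{proposition}\label{prop:gluing}
Let $x \in F(H_1(\partial M'))$.
\begin{enumerate}
\item If~$\Sigma$ is untwisted and all components of~$M$ are twisted, then $F(M',\rho) = 0$.
\item If~$\Sigma$ is twisted, or if the gluing is separating and~$M$ has an untwisted component, then $F(M,\rho)(\gamma \wedge x) = F(M',\rho)(x)$.
\item If~$M$ is connected and untwisted while~$M'$ is twisted, then $F(M,\rho)(\gamma \wedge x) = 4^n F(M',\rho)(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j = i_+ - i_-$ be the difference of the maps induced by the two inclusions of~$\Sigma$ into~$M$. The Mayer-Vietoris sequence gives an exact sequence
\begin{equation}\label{eq:MV}
0 \longrightarrow C \longrightarrow H_1(\Sigma) \stackrel{j}{\longrightarrow} H_1(M) \longrightarrow H_1(M') \longrightarrow K \longrightarrow 0
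\end{equation}
with $C = \coker(H_2(M) \to H_2(M'))$ and $K = \ker(j \colon H_0(\Sigma) \to H_0(M))$. In case (i) the group~$K$ is infinite. Since $H_1(\partial M') \to H_1(M')$ factors through $H_1(M)$, its cokernel is infinite, and $F(M',\rho)=0$.

In cases (ii) and (iii) the group~$K$ is finite. If $H_1(\partial M') \to H_1(M')$ has infinite cokernel, then so does $H_1(\Sigma) \oplus H_1(\partial M') \to H_1(M)$, and both sides vanish. We may therefore assume that this cokernel is finite.

For a 3-manifold~$X$, duality identifies
\begin{equation}
G(X) := \coker\big(H_2(\partial X) \to H_2(X)\big) \cong \ker\big(H^1(X) \to H^1(\partial X)\big) \, .
\end{equation}
This group is finite if and only if $H_1(\partial X) \to H_1(X)$ has finite cokernel. In that case it lies in the torsion subgroup of $H^1(X)$, so it is the kernel of $\Ext(H_0(X),\Z) \to \Ext(H_0(\partial X),\Z)$. For connected~$X$ it then has order~2 if $c(X) = 1/4$, and it is trivial otherwise.

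By assumption $G(M')$ is finite, and hence so is its quotient~$C$. Now~\eqref{eq:fubini} and~\eqref{eq:MV} give
\begin{equation}
F(M,\rho)(\gamma \wedge x) = \alpha^n F(M',\rho)(x) \, , \qquad
\alpha = \frac{c(M)\, t(H_1(\Sigma))}{|K| \, |C| \, c(M')} \, .
\end{equation}

If~$\Sigma$ is untwisted, then $H_0(\Sigma)$ and $H_1(\Sigma)$ are torsion-free. Hence $C = K = 0$ and $\alpha = c(M)/c(M')$. This is~1 in case (ii) and~4 in case (iii).

If~$\Sigma$ is twisted, then $H_2(\Sigma)=0$, so the sequence $0 \to G(M) \to G(M') \to C \to 0$ is exact. Thus $G(M)$ is finite, and it is trivial because each component of~$M$ has a twisted boundary component. It follows that $|C|\,c(M') = |G(M')|\,c(M') = 1/2$. For a separating gluing we have $c(M)=1/4$ and $K=0$. For a non-separating one we have $c(M) = 1/2$ and $K = \Z_2$. As $t(H_1(\Sigma)) = 2$, both cases give $\alpha = 1$.
\end{proof}

Applying part (ii) to two cylinders shows that $\gamma = \sum \gamma' \otimes \gamma''$ is a copairing:
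\begin{equation}\label{eq:copairing}
\sum \Big( \int y \wedge \gamma' \Big) \Big( \int \gamma'' \wedge z \Big) = \int y \wedge z \, .
\end{equation}
Write $\gamma = \gamma^\ev + \gamma^\odd$, according to whether both tensor factors are even or both are odd. If the identification of the local systems on $\Sigma_+$ and $\Sigma_-$ is changed by a sign, then~$\gamma$ is replaced by $\gamma^\ev - \gamma^\odd$.

The automorphism $-1$ of a local system acts trivially on $F^\ev$. Hence the space $F^\ev(\Sigma,\sigma) := F^\ev(H_1(\Sigma;\Z_\sigma))$ and its copairing $\gamma^\ev_\sigma$ depend canonically only on the class $\sigma \in H^1(\Sigma;\Z_2)$. In the same way, the restriction of $F(M,\rho)$ to arguments which are even on every boundary component depends only on the class~$\rho$.

\subsection{The untwisted sector}
\label{subsec:untwisted}

We return to constant coefficients and abbreviate $F(\Sigma) = F(H_1(\Sigma;\Z))$. A connected bordism $M \colon \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \Sigma$ defines an even multilinear map $F_M$ with values in $F(\Sigma)$ by
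\begin{equation}
\int F_M(x_1,\dots,x_k) \wedge z = F(M,0)(x_1 \wedge \dots \wedge x_k \wedge z) \qquad \text{for all } z \in F(\Sigma) \, .
\end{equation}
By Proposition~\ref{prop:gluing}(ii) and~\eqref{eq:copairing}, gluing the output of one bordism to an input of another corresponds to composing these maps. If~$M$ contains a closed non-separating surface, then $H_1(\partial M) \to H_1(M)$ has infinite cokernel, so $F_M = 0$.

Throughout, $\tr$ denotes the ordinary trace, taken without signs.

\begin{lemma}\label{lem:trace}
Let $M \colon \Sigma \sqcup \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \Sigma$ be connected. Let~$M'$ be obtained by identifying the two copies of~$\Sigma$, and let $\rho_\Sigma \in H^1(M';\Z_2)$ be dual to~$\Sigma$. Then for $x_j \in F^\ev(\Sigma_j)$,
\begin{equation}
\tr F_M(-,x_1,\dots,x_k) = 4^n F(M',\rho_\Sigma)(x_1 \wedge \dots \wedge x_k) \, .
\end{equation}
For $k=0$ we have $\tr F_M = \Delta(M)^n$, where
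\begin{equation}
\Delta(M) = \big| \coker \big( i_+ + i_- \colon H_1(\Sigma;\Z) \to H_1(M;\Z) \big) \big| \, .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi = F_M(-,x_1,\dots,x_k)$, and let~$\gamma$ be the copairing for constant coefficients. By~\eqref{eq:copairing},
\[
\tr \Phi = \sum \int \gamma'' \wedge \Phi \gamma' = \sum (-1)^{\deg \gamma'} \! \int \Phi\gamma' \wedge \gamma'' = F(M,0)\big( (\gamma^\ev - \gamma^\odd) \wedge x_1 \wedge \dots \wedge x_k \big) \, .
\]
The element $\gamma^\ev - \gamma^\odd$ belongs to the gluing with a sign, which produces the class $\rho_\Sigma$. So the first claim is Proposition~\ref{prop:gluing}(iii). The same element is the image of $\vol$ under $u \mapsto (u,u)$. If $i_+ + i_-$ is a rational isomorphism, the second claim therefore follows from~\eqref{eq:fubini}. Otherwise the cokernel is infinite, because $H_1(M)$ has at least half the rank of $H_1(\partial M)$, and both sides vanish.
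\end{proof}

\section{Orbifolds}
\label{sec:orbifolds}

Lemma~\ref{lem:trace} says that an \textsl{ungraded} trace in the untwisted sector is computed by a twisted amplitude. This is the basis of our construction. We define its input in Section~\ref{subsec:data}, construct the TQFT in Section~\ref{subsec:theory}, and prove Theorem~A in Section~\ref{subsec:Ks}.

\subsection{Kummer data}
\label{subsec:data}

A \textsl{bordism algebra}~$B$ consists of vector spaces $B(\Sigma)$ and of linear maps $B(M) \colon \bigotimes_i B(\Sigma_i) \to B(\Sigma)$ for all connected bordisms $M \colon \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \Sigma$, $k \geqslant 0$. These maps must be compatible with identities, permutations and composition. There are evident notions of morphisms and ideals.

A \textsl{$B$-module}~$Q$ is a family of vector spaces $Q(\Sigma)$ together with an extension of the algebra structure to $B \oplus Q$, such that operations with one argument in~$Q$ take values in~$Q$, and operations with at least two arguments in~$Q$ vanish. We denote this algebra by $B \ltimes Q$. Modules can be pulled back along morphisms of algebras.

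By Section~\ref{subsec:untwisted}, $F^\ev$ is a bordism algebra, and $F^\odd$ and~$F$ are modules over it. Here we forget the gradings. No Koszul signs arise, since at most one argument of an operation is odd.

\begin{definition}\label{def:datum}
Let $m \geqslant 1$ be an integer. A \textsl{Kummer datum of multiplicity~$m$} consists of
\begin{itemize}
\item a bordism algebra~$B$ with all $B(\Sigma)$ finite-dimensional,
\item a morphism $\pi \colon B \to F^\ev$,
\item a linear form $w \colon B(S^2) \to \C$,
\end{itemize}
subject to two conditions.
\begin{enumerate}
\item \textsl{Vanishing:} $B(M) = 0$ whenever~$M$ contains a closed non-separating surface.
\item \textsl{Traces:} For all connected $M \colon \Sigma \sqcup \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \Sigma$ and all $b_j \in B(\Sigma_j)$,
\begin{equation}
\tr_{B(\Sigma)} B(M)(-,b_1,\dots,b_k) = m \cdot \tr_{F(\Sigma)} F_M(-,\pi b_1,\dots,\pi b_k) \, .
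\end{equation}
\end{enumerate}
\end{definition}

There is no condition on~$w$. This is the source of the continuous parameters.

\subsection{The orbifold theory}
\label{subsec:theory}

Put $F^\tw(\Sigma) = \bigoplus_{\sigma \neq 0} F^\ev(\Sigma,\sigma)$. Let $M \colon \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \emptyset$ be connected, and let $x_i \in F^\ev(\Sigma_i) \oplus F^\tw(\Sigma_i)$ have components $x_i^\sigma \in F^\ev(\Sigma_i,\sigma)$. We define
\begin{equation}\label{eq:D}
D(M)(x_1,\dots,x_k) = \frac12 \sum_{0 \neq \rho \in H^1(M;\Z_2)} F(M,\rho)\big( x_1^{\rho|\Sigma_1} \wedge \dots \wedge x_k^{\rho|\Sigma_k} \big) \, .
\end{equation}
One should think of~$D$ as the contribution of a single fixed point.

\begin{construction}\label{con:orbifold}
Let $(B,\pi,w)$ be a Kummer datum of multiplicity~$m$, and set
\begin{equation}\label{eq:N}
N = 4^{n+1} m \, .
\end{equation}
\begin{enumerate}
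\item The state space of~$\Sigma$ is
\begin{equation}
E(\Sigma) = B(\Sigma) \oplus B(\Sigma^\rev)^* \oplus F^\tw(\Sigma)^{\oplus N} \, .
\end{equation}
We write its elements as $e = (b,\beta,\tau_1,\dots,\tau_N)$, and we put $q_p e = \pi b + \tau_p$ for $p \in \{1,\dots,N\}$.
\item Let $M \colon \Sigma_1 \sqcup \dots \sqcup \Sigma_k \to \emptyset$ be connected. Denote by $M_{(i)}$ the same manifold viewed as a bordism $\bigsqcup_{j \neq i} \Sigma_j \to \Sigma_i^\rev$. Denote by $M_{(0)} \colon \bigsqcup_j \Sigma_j \to S^2$ the result of removing a ball, and put $w_M = w \circ B(M_{(0)})$.
\item The amplitude of~$M$ on states $e_i = (b_i,\beta_i,\dots) \in E(\Sigma_i)$ is
\begin{align}
E(M)(e_1,\dots,e_k) &= w_M(b_1,\dots,b_k) + \sum_{i=1}^k \beta_i \Big( B(M_{(i)})\big( (b_j)_{j \neq i} \big) \Big) \nonumber \\
&\qquad + \sum_{p=1}^N D(M)(q_p e_1, \dots, q_p e_k) \, . \label{eq:E}
\end{align}
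\end{enumerate}
\end{construction}

We call the three parts of~\eqref{eq:E} the $w$-term, the $\beta$-terms and the $D$-terms.

\begin{theoremdefinition}\label{thm:orbifold}
For every Kummer datum, Construction~\ref{con:orbifold} extends to a TQFT $\zz \colon \Bord \to \Vect$, which we call its \textsl{Kummer orbifold}. On a closed connected 3-manifold~$M$ it takes the value
\begin{equation}\label{eq:closed}
\zz(M) = w_M + 2m \sum_{\rho \neq 0} |H_1(M;\Z_\rho)|^n \, .
\end{equation}
\end{theoremdefinition}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:amplitudes} in three steps.

\textsl{Step 1: The pairing.}
Write $w(b,b')$ for the $w$-term of the cylinder. The amplitude of the cylinder is
\begin{equation}
\langle e,e' \rangle = w(b,b') + \beta(b') + \beta'(b) + \frac12 \sum_p \sum_{\sigma \neq 0} \int \tau_p^\sigma \wedge \tau_p'^{\,\sigma} \, ,
\end{equation}
and this is non-degenerate. Choose bases $(u_a)$ of $B(\Sigma)$ and $(v_c)$ of $B(\Sigma^\rev)$. Their dual bases $(u^a)$ and $(v^c)$ lie in $E(\Sigma^\rev)$ and $E(\Sigma)$, respectively. The copairing is $\Gamma = \Gamma_B + \Gamma_\tw$ with
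\begin{equation}
\Gamma_B = \sum_a u_a \otimes u^a + \sum_c v^c \otimes v_c - \sum_{a,c} w(u_a,v_c)\, v^c \otimes u^a \, , \qquad
\Gamma_\tw = 2 \sum_p \sum_{\sigma \neq 0} \gamma^\ev_{\sigma,p} \, ,
\end{equation}
where $\gamma^\ev_{\sigma,p}$ is $\gamma^\ev_\sigma$ placed in the $p$-th copy of $F^\tw$.

In the next two steps we fix states $e_j = (b_j,\beta_j,\dots)$ on the boundary of~$M'$ and indicate them by dots.

\textsl{Step 2: Separating gluings.}
Let $M = M_1 \sqcup M_2$ with $\Sigma_+ \subset \partial M_1$ and $\Sigma_- \subset \partial M_2$. View $M_1$ as a bordism to $\Sigma^\rev$ and $M_2$ as a bordism to~$\Sigma$. Applying~$B$ and inserting the $b_j$ gives $y_1 \in B(\Sigma^\rev)$ and $y_2 \in B(\Sigma)$. By~\eqref{eq:E} we have $E(M_1)(v^c,\dots) = v^c(y_1)$ and $E(M_2)(u^a,\dots) = u^a(y_2)$. The contraction with $\Gamma_B$ is therefore
\begin{equation}\label{eq:sep}
E(M_1)(y_2,\dots) + E(M_2)(y_1,\dots) - w(y_2,y_1) \, .
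\end{equation}
The position of the ball removed from~$M'$ is immaterial, so each of the three $w$-terms in~\eqref{eq:sep} equals that of $E(M')$. They occur with coefficients $1+1-1$. The $\beta$-terms in~\eqref{eq:sep} add up to those of $E(M')$, because~$B$ respects composition.

It remains to compare the $D$-terms for each~$p$. A class~$\rho$ on~$M'$ is the same as a pair of classes $\rho_1,\rho_2$ on $M_1,M_2$ with a common restriction~$\sigma$ to~$\Sigma$. The nonzero classes fall into three groups.
\begin{itemize}
\item Exactly one of $\rho_1,\rho_2$ is zero. Since~$\pi$ is a morphism, $\pi y_2$ is the value of $F_{M_2}$ on the $\pi b_j$. By Proposition~\ref{prop:gluing}(ii), the classes with $\rho_2=0$ thus give the $D$-term of $E(M_1)(y_2,\dots)$. Likewise, those with $\rho_1=0$ give the $D$-term of $E(M_2)(y_1,\dots)$.
\item Both are nonzero and $\sigma = 0$. These classes contribute nothing, by Proposition~\ref{prop:gluing}(i).
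\item $\sigma \neq 0$. By Proposition~\ref{prop:gluing}(ii), $F(M',\rho)$ is the contraction of $F(M_1,\rho_1) \otimes F(M_2,\rho_2)$ with~$\gamma$. All other arguments are even, so only $\gamma^\ev_\sigma$ contributes. As $\frac12 \cdot \frac12 \cdot 2 = \frac12$, these classes give the contraction with $\Gamma_\tw$.
\end{itemize}

\textsl{Step 3: Non-separating gluings.}
Now~$M$ is connected. The $w$-term and the $\beta$-terms of $E(M')$ vanish by Definition~\ref{def:datum}(i). A class on~$M$ comes from~$M'$ if and only if it has the same restriction~$\sigma$ to $\Sigma_+$ and $\Sigma_-$. It then comes from exactly two classes, which correspond to the two ways of gluing the local system. Again the nonzero classes~$\rho$ on~$M'$ fall into three groups.
\begin{itemize}
\item $\sigma \neq 0$. By Proposition~\ref{prop:gluing}(ii), the two gluings give the contractions with $\gamma^\ev + \gamma^\odd$ and $\gamma^\ev - \gamma^\odd$. Their sum is the contraction with $2\gamma^\ev_\sigma$. So these classes give the contraction of $E(M)$ with $\Gamma_\tw$.
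\item $\sigma = 0$ and $\rho|_M \neq 0$. These classes contribute nothing, by Proposition~\ref{prop:gluing}(i).
\item $\rho|_M = 0$, that is, $\rho = \rho_\Sigma$. Summed over~$p$, this class contributes
\begin{equation}\label{eq:lefschetz}
\frac N2 \, F(M',\rho_\Sigma)\big( {\textstyle\bigwedge_j} \pi b_j \big) \, .
\end{equation}
\end{itemize}
We have to show that~\eqref{eq:lefschetz} is the contraction of $E(M)$ with $\Gamma_B$. The third part of $\Gamma_B$ gives zero, since~\eqref{eq:E} vanishes if two arguments lie in the summands $B^*$. The first part gives the trace on $B(\Sigma)$ of the operator obtained by viewing~$M$ as a bordism to~$\Sigma$ and inserting the $b_j$. The second part gives the analogous trace on $B(\Sigma^\rev)$. By Definition~\ref{def:datum}(ii) and Lemma~\ref{lem:trace}, each of the two traces equals $4^n m \, F(M',\rho_\Sigma)(\bigwedge_j \pi b_j)$. By~\eqref{eq:N} their sum is~\eqref{eq:lefschetz}.

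\medskip

This proves that~$E$ extends to a TQFT. For closed~$M$ and $\rho \neq 0$ we have $F(M,\rho) = 4^{-n} |H_1(M;\Z_\rho)|^n$, which gives~\eqref{eq:closed}.
\end{proof}

\begin{remark}
In the picture of the introduction,~\eqref{eq:N} is the holomorphic Lefschetz formula. For a torus~$X$ of complex dimension $2n$, the untwisted sector has the size corresponding to $4m = \dim H^*(X,\mathcal O) = 4^n$. Then $N = 2^{4n}$ is the number of fixed points of $-1$. The construction shows that only the relation between~$N$ and~$m$ matters, and that no actual target space is needed.
\end{remark}

\subsection{The smallest Kummer orbifolds}
\label{subsec:Ks}

\begin{proof}[Proof of Theorem A]
Take $\Bord = \Bord_3$ and $n=2$. Let $B = F^\ev \ltimes F^\odd$, let~$\pi$ be the projection, and let~$w$ be multiplication by~$s$ on $B(S^2) = \C$. The vanishing condition holds by Section~\ref{subsec:untwisted}. For the trace condition we may assume that each $b_j$ is even or odd. If all are even, then $B(M)(-,b_1,\dots,b_k)$ equals $F_M(-,b_1,\dots,b_k)$. If some $b_j$ is odd, then the first operator has square zero and $\pi b_j = 0$, so both traces vanish. Hence $(B,\pi,w)$ is a Kummer datum of multiplicity~1. Let $\K_s$ be its orbifold.

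For closed~$M$ we have $w_M = s\,|H_1(M;\Z)|^2$, so~\eqref{eq:closed} becomes~\eqref{eq:Ks}. In particular $\K_s(S^3) = s$, and the theories are pairwise non-isomorphic.

We have $N=64$ and $\dim B(\Sigma_g) = 16^g$. For each of the $4^g-1$ nonzero classes~$\sigma$, the space $F^\ev(\Sigma_g,\sigma)$ has dimension~1 if $g=1$, and $\frac12 \cdot 16^{g-1}$ if $g \geqslant 2$. Adding up gives the stated dimensions.

Construction~\ref{con:orbifold} is natural, so a mapping class acts on $E(\Sigma)$ by the map which it induces on each summand. The summand $B(\Sigma)$ contains $H_1(\Sigma;\C)$ as a subrepresentation. Hence non-separating Dehn twists have infinite order.

The space $E(S^2)$ has a basis consisting of $1 \in B(S^2)$ and the dual vector~$x$. On such basis vectors, the amplitude of a 3-sphere with holes is~$s$ if no argument is~$x$, it is~1 if exactly one argument is~$x$, and it vanishes otherwise. This describes the Frobenius algebra $\C[x]/(x^2)$ with counit $1 \mapsto s$, $x \mapsto 1$. As this algebra is local, $\K_s$ is indecomposable \cite[Thm.\,1]{Sa}. Finally, the sphere algebra is semisimple for direct sums of Reshetikhin-Turaev theories, and also for all theories which extend to the circle \cite{BDSV}.
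\end{proof}

\begin{example}
One can test~\eqref{eq:positivity} directly against~\eqref{eq:Ks}. Let $M = \Sigma_g \times S^1$. For each of the $4^g$ classes~$\rho$ which are nonzero on the circle we have $H_1(M;\Z_\rho) \cong \Z_2^{2g}$. Together they contribute $2 \cdot 4^g \cdot 16^g$. For the remaining classes the homology is infinite, unless $g=1$. In that case three further classes contribute $2 \cdot 16$ each, and $128 + 96 = 224$.
\end{example}

\section{Finite type invariants}
\label{sec:finitetype}

We now produce Kummer data from invariants of closed 3-manifolds. Section~\ref{subsec:tangles} recalls the presentation of bordisms by tangles. In Section~\ref{subsec:bosonisation} we prove the general criterion, and in Section~\ref{subsec:LMO} we apply it to the LMO invariant.

\subsection{Tangles and their representations}
\label{subsec:tangles}

Let~$\T$ be the following category. Its objects are the integers $g \geqslant 0$. A morphism $g \to g'$ is an isotopy class of framed oriented tangles in the cube, consisting of~$g$ \textsl{lower arcs}, $g'$ \textsl{upper arcs} and any number of closed components. The $i$-th lower arc joins the marked points $2i-1$ and $2i$ of the bottom face, and the $i$-th upper arc joins those of the top face. Strands point upwards at odd points and downwards at even points. Composition is stacking, so that upper and lower arcs combine into closed components. For $g>0$ we adjoin identities formally.

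Let $V_g$ be a ball with~$g$ one-handles attached at the pairs of marked points, and let $\Sigma_g = \partial V_g$. Place a tangle $T \colon g \to g'$ in $S^2 \times [0,1] \subset S^3$. The two complementary balls, together with neighbourhoods of the framed arcs, form copies of $V_g$ and $V_{g'}$. Removing them and performing surgery on the closed components gives a connected bordism $M_T \colon \Sigma_g \to \Sigma_{g'}$. Its weight is the signature of the 4-manifold $X_T$ obtained from $D^4$ by attaching 2-handles along the closed components. The next lemma is standard, cf.~\cite[Ch.\,IV]{Tu} and \cite{Ke2}.

\begin{lemma}\label{lem:surgery}
The assignment $T \mapsto M_T$ is a functor $\T \to \Bord$. Every connected bordism $\Sigma_g \to \Sigma_{g'}$ is of the form $M_T$.
\end{lemma}

\begin{proof}
Glue $X_T$ and $X_{T'}$ along the common handlebody. Gluing along its ball is a boundary connected sum. Gluing along a one-handle amounts to attaching a 2-handle along the circle formed by the two arcs. So the result is $X_{T' \circ T}$, which proves functoriality.

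Given a connected bordism~$M$, present $\widehat M$ by surgery on a link and isotope the two handlebodies off the surgery tori. This yields a tangle. Its weight can be adjusted by adding split unknots of framing $\pm 1$.
\end{proof}

A \textsl{representation} of~$\T$ is a functor~$P$ to finite-dimensional vector spaces. Its \textsl{character} is the function $T \mapsto \tr P(T)$ on all endomorphisms, including identities. For example, $g \mapsto F(\Sigma_g)$ is a representation, which we denote by $F_n$ to display~$n$. By Lemma~\ref{lem:trace} its character is $\Delta^n$, where $\Delta(T) := \Delta(M_T)$.

We will use the Jordan-H\"older theory of representations, which follows from idempotent truncation as in \cite[Sect.\,6.2]{Gr}. Namely, $S \mapsto S(g)$ is a bijection between isomorphism classes of simple representations with $S(g) \neq 0$ and of finite-dimensional simple modules over the algebra $\C\T(g,g)$. For any such~$g$, the multiplicity $[P:S]$ of~$S$ as a subquotient of~$P$ equals $[P(g):S(g)]$. As we are in characteristic zero, the multiplicities and the character of~$P$ determine each other.

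\subsection{Bosonisation}
\label{subsec:bosonisation}

A framed link~$L$ is an endomorphism of~$0$ in~$\T$, and $\widehat M_L$ is the result of surgery on~$L$.

\begin{definition}
Let $n \geqslant 0$ be even. A $\C$-valued invariant~$I$ of closed connected 3-manifolds in $\Bord$ is \textsl{fermionic of rank~$n$} if there are an integer $r \geqslant 1$, a representation~$P$ of~$\T$ with character $r \Delta^n$, and elements $v \in P(0)$, $\xi \in P(0)^*$, such that
\begin{equation}
I(\widehat M_L) = \xi\big(P(L)v\big) \qquad \text{for all framed oriented links } L \, .
\end{equation}
\end{definition}

The representation~$P$ is not required to be invariant under Kirby moves.

\begin{theorem}\label{thm:bosonisation}
Let~$I$ be fermionic of rank~$n$. Then there are an integer $m \geqslant 1$ and a TQFT $\zz \colon \Bord \to \Vect$ such that for all closed connected~$M$,
\begin{equation}\label{eq:bosonisation}
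\zz(M) = |H_1(M;\Z)|^2 \, I(M) + 2m \sum_{\rho \neq 0} |H_1(M;\Z_\rho)|^{n+2} \, .
\end{equation}
In particular, $\zz$ agrees with~$I$ on integral homology spheres.
\end{theorem}

\begin{proof}
Replace $I$, $P$ and~$n$ by $|H_1|^2 I$, $P \otimes F_2$ and $n+2$. Then~$I$ is still fermionic, $n \geqslant 2$, and~$I$ vanishes on manifolds with positive first Betti number. By Theorem~\ref{thm:orbifold} it suffices to find a Kummer datum with $w_M = I(M)$ for all closed~$M$. We write $F = F_n$.

\textsl{Step 1: The algebra generated by manifolds.}
Let $\mathcal M(\Sigma)$ be the vector space whose basis is the set of connected bordisms $\emptyset \to \Sigma$. Gluing makes~$\mathcal M$ a bordism algebra, and $M \mapsto F_M$ is a morphism $\pi \colon \mathcal M \to F^\ev$. Extend~$I$ linearly and define
\begin{equation}
J(\Sigma) = \big\{ x \in \mathcal M(\Sigma) \,\big|\, \pi x = 0 \text{ and } I(y \circ x) = 0 \text{ for all connected } y \colon \Sigma \to \emptyset \big\} \, .
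\end{equation}
If one fills all inputs but one of a connected bordism and caps off its output, the result is a connected bordism to~$\emptyset$. Hence~$J$ is an ideal. Let $B_0 = \mathcal M/J$. Both~$\pi$ and the form $w(x) = I(D^3 \circ x)$ descend to $B_0$, and $w_M = I(M)$ for closed~$M$. A closed non-separating surface remains non-separating in every composite, and both~$\pi$ and~$I$ vanish in its presence. So $B_0$ satisfies the vanishing condition.

\textsl{Step 2: Its composition factors.}
By Lemma~\ref{lem:surgery}, the map $\C\T(0,g) \to \mathcal M(\Sigma_g)$, $T \mapsto M_T \circ D^3$, is surjective. Consider also the map
\begin{equation}\label{eq:generated}
\C\T(0,g) \longrightarrow P(g) \oplus F(g) \, , \qquad T \longmapsto \big( P(T)v , \, F(T)1 \big) \, .
\end{equation}
Every connected $y \colon \Sigma_g \to \emptyset$ has the form $D^3 \circ M_{T'}$, and then $I(y \circ M_T \circ D^3) = \xi(P(T')P(T)v)$. So the kernel of~\eqref{eq:generated} is mapped into $J(\Sigma_g)$. It follows that the spaces $B_0(\Sigma)$ are finite-dimensional, and that $B_0$, viewed as a representation of~$\T$, is a subquotient of $P \oplus F$. The character of $P \oplus F$ is $m\Delta^n$ with $m = r+1$. Therefore
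\begin{equation}
k_S := m\,[F:S] - [B_0:S] \geqslant 0 \qquad \text{for every simple representation } S \, .
\end{equation}

\textsl{Step 3: Adding the missing factors.}
By Lemma~\ref{lem:surgery}, a subrepresentation of~$F$ is stable under all connected bordisms between the surfaces $\Sigma_g$. We transport it to all other connected surfaces along isomorphisms. It then becomes a $B_0$-submodule of~$F$. Indeed, $B_0$ is spanned by manifolds, and an operation whose arguments in $B_0$ are manifolds acts on~$F$ as the bordism obtained by gluing them in.

Each~$S$ with $k_S > 0$ is a subquotient of~$F$, and so it can be realised as a $B_0$-module. Put
\begin{equation}
Q = \bigoplus_S S^{\oplus k_S} \, , \qquad B = B_0 \ltimes Q \, ,
\end{equation}
and extend~$\pi$ and~$w$ by zero on~$Q$. By construction the spaces $B(\Sigma)$ are finite-dimensional, and as a representation of~$\T$ the algebra~$B$ has character $m\Delta^n$. The vanishing condition holds on~$Q$ because it holds on~$F$.

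For the trace condition we may assume that $\Sigma = \Sigma_g$, and that each $b_j$ either is a manifold or lies in~$Q$. If some $b_j$ lies in~$Q$, then the operator on $B(\Sigma)$ has square zero and $\pi b_j = 0$, so both traces vanish. If all $b_j$ are manifolds, gluing them in produces a bordism $M_T$, and the condition is the equality of characters at~$T$. So $(B,\pi,w)$ is a Kummer datum of multiplicity~$m$.
\end{proof}

\subsection{The LMO invariant}
\label{subsec:LMO}

Fix $d \geqslant 1$ and an even integer $n \geqslant 3d$. Let~$\A$ be the algebra of closed trivalent diagrams over~$\C$, modulo the AS and IHX relations and modulo diagrams of degree $>d$. The degree is half the number of vertices, and~$\theta$ denotes the theta graph.

We use the framed Kontsevich integral, which is a functor on parenthesised framed oriented tangles. Let~$\nu$ be its value on the unknot. Let $\check Z(L)$ be its value on a link~$L$, with an extra factor~$\nu$ inserted in each component. The map $\iota_n$ from diagrams on circles to~$\A$ is defined as follows \cite[Lem.\,1.1, Def.\,2.1]{BGRT}. Apply the inverse of the symmetrisation map on each component, and keep the terms with exactly $2n$ legs on each component. Then sum over all ways of joining the legs of each component in pairs, and replace every closed loop by $-2n$.

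We need the following known results.
\begin{itemize}
\item[(L1)] The values $z_\pm$ of $\iota_n \check Z$ on the $\pm1$-framed unknots have constant term $(\mp 1)^n = 1$. If the linking matrix of~$L$ has $\varsigma_+$ positive and $\varsigma_-$ negative eigenvalues, then $\Omega_n(M) = z_+^{-\varsigma_+} z_-^{-\varsigma_-} \iota_n \check Z(L)$ depends only on the 3-manifold~$M$ obtained by surgery on~$L$ \cite{LMO}.
\item[(L2)] On integral homology spheres, $\Omega_n$ is the image of the LMO invariant~$\Omega$ in~$\A$ \cite{LMO, BGRT}.
\item[(L3)] $z_+/z_- = \exp(-\theta/8)$ \cite{BL}.
\end{itemize}
Let $z = (z_+z_-)^{1/2}$, with constant term~1, and let $\# L$ be the number of components of~$L$. The weight of $M = \widehat M_L$ is $\varsigma = \varsigma_+ - \varsigma_-$, and $\#L = \varsigma_+ + \varsigma_- + b_1(M)$. Therefore
\begin{equation}\label{eq:weightedLMO}
\widetilde\Omega(M) := z^{-\#L} \, \iota_n \check Z(L) = z^{-b_1(M)} \exp(-\varsigma\theta/16) \, \Omega_n(M)
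\end{equation}
is an invariant of closed connected weighted 3-manifolds.

To extend $\widetilde\Omega$ to a representation of~$\T$ we evaluate diagrams in a universal odd Lie superalgebra. Let~$W$ be a purely odd super vector space of dimension $2n$ with a non-degenerate supersymmetric form. Symmetric and exterior powers are now taken in the super sense. Thus $S(W)$ is a Grassmann algebra of dimension $4^n$, and $\Lambda^3 W$ is purely odd.

Let $\widetilde R = S((\Lambda^3W)^*)$. The tautological even element of $\widetilde R \otimes \Lambda^3 W$ defines a skew bracket on $\widetilde R \otimes W$ for which the form is invariant. Let~$R$ be the quotient of $\widetilde R$ by the ideal generated by the coefficients of the Jacobi identity, which are quadratic, and by all elements of degree $>2d$. Then~$R$ is a finite-dimensional local supercommutative algebra, whose maximal ideal we denote by~$\m$. By construction $\g = R \otimes W$ is a metric Lie superalgebra over~$R$. Its weight system gives an algebra map $\omega \colon \A \to R$.

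The following observation is due to Kontsevich \cite{Ko}. We recall the argument.

\begin{lemma}\label{lem:injective}
The map~$\omega$ is injective.
\end{lemma}

\begin{proof}
Let $k \leqslant d$. Since $n \geqslant 3k$, the fundamental theorems of invariant theory say that the perfect matchings of $6k$ points give a basis of the $\mathrm{Sp}_{2n}$-invariants in $(W^*)^{\otimes 6k}$. Antisymmetrise within $2k$ triples and symmetrise over the triples. This identifies the invariants in the degree $2k$ part of $\widetilde R$ with the trivalent diagrams with $2k$ vertices modulo AS, and the identification is given by the weight system.

The degree $2k$ part of the Jacobi ideal is the image of an equivariant map from $(W^*)^{\otimes 4} \otimes (W^*)^{\otimes (6k-6)}$. As $\mathrm{Sp}_{2n}$ is reductive, its invariants are spanned by the images of perfect matchings. These images are the IHX relations.
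\end{proof}

\begin{proposition}\label{prop:LMO}
For every linear form~$\varphi$ on~$\A$, the invariant $\varphi \circ \widetilde\Omega$ is fermionic of rank~$n$.
\end{proposition}

\begin{proof}
\textsl{Step 1: The representation.}
Let~$U$ be the enveloping algebra of~$\g$ over~$R$. By the Poincar\'e-Birkhoff-Witt theorem \cite[Sect.\,1.3.7]{DM}, symmetrisation is an isomorphism of $\g$-modules $R \otimes S(W) \to U$. So~$U$ is free of finite rank over~$R$, and $U/\m U = S(W)$. In particular~$\m$ and~$\g$ generate a nilpotent ideal of~$U$. Hence only finitely many terms of a Kontsevich integral survive the weight system of~$\g$.

Define $\lambda \colon U \to R$ by projecting to $R \otimes S^{2n}(W)$ and summing over all ways of contracting the $2n$ factors in pairs. As the form is invariant, $\lambda$ vanishes on $[\g,U]$, and therefore on all supercommutators. So~$\lambda$ can be applied to a circle of a diagram. A closed loop has the value $\operatorname{sdim} W = -2n$. By the description of $\iota_n$ above, applying~$\lambda$ to all circles gives $\omega \circ \iota_n$.

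Set $P(g) = U^{\otimes_R g}$, and fix a parenthesisation of $2g$ points for each~$g$. Given $T \colon g \to g'$, take its Kontsevich integral, insert~$\nu$ in each closed component and each lower arc, and apply the weight system. To evaluate $P(T)$ on $u_1 \otimes \dots \otimes u_g$, close up the $i$-th lower arc by an interval labelled $u_i$, and apply $\omega(z)^{-1}\lambda$ to all circles. What remains on the upper arcs is an element of $P(g')$. All of this takes place in the symmetric monoidal category of $R$-supermodules, and $P(T)$ is even and $R$-linear.

The Kontsevich integral is functorial, and each circle created by stacking contains exactly one lower arc. Hence~$P$ is a functor. We now forget the gradings and regard it as a representation of~$\T$ over~$\C$. A link~$L$ acts on $P(0) = R$ by multiplication with $\omega(\widetilde\Omega(\widehat M_L))$. By Lemma~\ref{lem:injective} there is $\xi \in R^*$ with $\xi \circ \omega = \varphi$, and we take $v = 1$. It remains to show that~$P$ has character $(\dim_\C R)\,\Delta^n$.

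\textsl{Step 2: The character as a determinant.}
On identities the claim holds, as $\dim_\C P(g) = (\dim_\C R)\,4^{ng}$ and $\Delta(\mathrm{id}_g) = 4^g$. Let $T \colon g \to g$ be a tangle. Filtering the free module $P(g)$ by the powers of~$\m$ gives
\begin{equation}
\tr P(T) = (\dim_\C R) \, \tr \overline P(T) \, , \qquad \text{where } \overline P = P/\m P \, .
\end{equation}
Modulo~$\m$ the bracket vanishes. So all chords commute, and the associator,~$\nu$ and $\omega(z)$ become~1. The Kontsevich integral reduces to the Gaussian $\exp \big( \frac12 \sum_{j,k} l_{jk} (\psi_j,\psi_k) \big)$. Here $(l_{jk})$ is the linking matrix of all components of~$T$, with arcs closed up by straight segments. We view the copy of $S(W)$ on the $j$-th component as the functions of an odd variable $\psi_j$.

In these terms~$\lambda$ is a Berezin integral, normalised by $\lambda(\exp \frac12(\psi,\psi)) = (-1)^n = 1$. It follows that the Gaussian of any symmetric matrix~$A$ has integral $(\det A)^n$.

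Denote the $i$-th upper and lower arcs by $i^+$ and $i^-$. The map $\overline P(T)$ is an integral operator. Its kernel, a function of the $\psi_{i^+}$ and $\psi_{i^-}$, is the Gaussian integrated over the variables of the closed components. The supertrace of such an operator is the integral of the kernel over the locus $\psi_{i^-} = \psi_{i^+}$. Composing with the parity operator shows that the ordinary trace is the integral over $\psi_{i^-} = -\psi_{i^+}$. Hence
\begin{equation}
\tr \overline P(T) = (\det A)^n \, ,
\end{equation}
where~$A$ is the Gram matrix of the form $(l_{jk})$ on the vectors $e_{i^+} - e_{i^-}$ and $e_c$. Here $e_j$ is the basis vector of the $j$-th component, and~$c$ runs over the closed components.

\textsl{Step 3: The determinant as an order.}
The group $H_1(M_T;\Z)$ is generated by the meridians $\mu_j$ of all components. The longitudes are $\ell_j = \sum_k l_{jk}\mu_k$, and the relations are $\ell_c = 0$. The meridian and longitude of the $i$-th handle of $\Sigma_g$ map to $\mu_{i^+}$ and $\ell_{i^+}$ on the outgoing boundary. On the incoming boundary they map to $\mu_{i^-}$ and $-\ell_{i^-}$, since upper and lower arcs traverse the handle in opposite directions. Passing to the cokernel of $i_+ + i_-$ therefore adds the relations
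\begin{equation}
\mu_{i^-} = -\mu_{i^+} \, , \qquad \ell_{i^+} - \ell_{i^-} = 0 \, .
\end{equation}
After eliminating the $\mu_{i^-}$, the presentation matrix is~$A$. So $|\det A| = \Delta(T)$, and as~$n$ is even we obtain $\tr \overline P(T) = \Delta(T)^n$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $d \geqslant 1$ such that~$\varphi$ vanishes in degrees $>d$, and an even $n \geqslant 3d$. By Proposition~\ref{prop:LMO}, $I = \varphi \circ \widetilde\Omega$ is fermionic. By~\eqref{eq:weightedLMO} and (L2), it agrees with~$f$ on integral homology spheres of weight zero. Theorem~\ref{thm:bosonisation} for $\Bord = \Bordw$ gives the first claim. If~$\varphi$ vanishes on all multiples of~$\theta$, then~\eqref{eq:weightedLMO} shows that~$I$ does not depend on the weight. In that case Theorem~\ref{thm:bosonisation} applies with $\Bord = \Bord_3$.
\end{proof}

\begin{remark}
\begin{enumerate}
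\item On closed connected manifolds, partition functions add under direct sums of TQFTs and multiply under tensor products. On integral homology spheres $\K_s$ is the constant~$s$. So the invariants of integral homology spheres which come from TQFTs $\Bordw \to \Vect$ form a $\C$-algebra. By Theorem~B it contains every complex polynomial in Reshetikhin-Turaev invariants and finite type invariants.
\item The sum over~$\rho$ in~\eqref{eq:bosonisation} is empty for $\Z_2$-homology spheres. It cannot be omitted in general, since the first term alone vanishes on all $\Sigma_g \times S^1$, in conflict with~\eqref{eq:positivity}.
\item We have not classified the nilpotent theories. In particular we do not know whether every one of them arises by orbifolding deformed free fermions coupled to a Reshetikhin-Turaev theory.
\end{enumerate}
\end{remark}

\end{document}
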